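\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\I}{\mathcal I}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\RHom}{R\mathcal Hom}
\newcommand{\RG}{R\Gamma}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{\textbf{A finiteness theorem for the solutions of arbitrary coherent $\D$-modules}}
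\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Kashiwara's finiteness theorem from holonomic to arbitrary coherent $\D$-modules. If a system on a complex manifold of dimension $n$ has a characteristic variety of dimension $n+d$, then its complex of holomorphic solutions is, at every point and in every degree, no larger than the space of holomorphic functions of $d$ variables. Precisely, the restriction morphisms are homotopic to operators whose $k$-th singular value is $O(e^{-ck^{1/d}})$. The bound is optimal for every system. Both facts follow from the computation of the microsupport of the solution complex modulo an arbitrary operator ideal.
\end{abstract}

{\small\noindent\textit{2020 MSC.} Primary 32C38; Secondary 35A27, 35N10, 47L20.

\noindent\textit{Keywords and phrases:} $\D$-modules, non-holonomic systems, microsupport, functional dimension.}

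\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The topological study of linear differential systems begins with a finiteness theorem of M.~Kashiwara \cite{K75}: the complex of holomorphic solutions of a holonomic $\D$-module is constructible. At generic points this amounts to the theorem of Frobenius. Its force is that it holds at singular points and in all degrees. M.~Kashiwara and P.~Schapira conjectured the analogue for tempered solutions \cite{KS03}. G.~Morando proved the finiteness part in \cite{Mo10} and the whole conjecture in \cite{Mo13}, and tempered solutions led to the irregular Riemann--Hilbert correspondence of A.~D'Agnolo and M.~Kashiwara \cite{DK}.

These results concern systems whose characteristic variety has the least possible dimension, the dimension $n$ of the manifold. If it has dimension $n+d$, one expects the solutions to depend on functions of $d$ variables. At generic points this is the content of Cartan--K\"ahler theory and of the Cauchy--Kowalevskaya--Kashiwara theorem \cite{K70}; see \cite{KL} for the count of formal solutions. At a singular point there may be no non-characteristic Cauchy problem, and the higher cohomology is in general not Hausdorff. For instance, $1-z_1\partial_{z_2}$ has dense range in $\Oo_{\C^2,0}$ and is not surjective. In this paper we prove that the expected finiteness holds at all points and in all degrees.

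Following A.~N.~Kolmogorov \cite{Ko}, we read the number of variables on restriction operators. Between concentric polydiscs of $\C^d$, their singular values decay like $e^{-ck^{1/d}}$. Let $\I_d$ be the ideal of operators with such a decay, and $\I_0$ the ideal of operators of finite rank. Consider a bounded complex $(E^\bullet,P)$ of holomorphic differential operators whose characteristic variety has dimension at most $n+d$. We show that near any point, and more generally near any Stein compact set, there is a homotopy formula
\begin{equation*}
 f=Phf+hPf+Tf\qquad\text{with } h \text{ bounded and } T\in\I_d .
\end{equation*}
Thus $O(m^d)$ parameters describe, up to an error $e^{-m}$, both the solutions and the obstructions to solvability. Conversely, such a formula at every point forces the bound $n+d$ (Theorem \ref{thm:finite}). We make no assumption on multiplicities, lower order terms, or the singularities of the characteristic variety. For $d=0$ the statement is a form of Kashiwara's theorem.

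The result comes from a microlocal one. To each nonzero two-sided ideal $\I$ of operators on Hilbert space we attach a complex of sheaves $\Sol_\I(\M)$, the solutions of $\M$ modulo $\I$. Let $d$ be the largest integer with $\I_d\subset\I$. Our main theorem (Theorem \ref{thm:main}) states that
\begin{equation*}
 \MS(\Sol_\I(\M))=\text{the union of the components of $\ch\M$ of dimension}>n+d .
\end{equation*}
It refines the equality $\MS(\Sol(\M))=\ch\M$ of Kashiwara--Schapira \cite[Theorem 11.3.3]{KS}. It also shows that only an integer number of variables can occur. As an application, an analytic system on a compact real manifold has at most $O(\lambda^d)$ independent exponentially accurate quasimodes of frequency at most $\lambda$ (Corollary \ref{cor:quasi}).

Here is the plan. Section 1 collects the facts we quote. In Section 2 we construct $\Sol_\I$ and relate its vanishing to the homotopy formula. Section 3 contains the proof, in two parts. First we study the obstruction to extending solutions across the boundary of a convex cylinder, where Weierstrass division eliminates the variables along the axis. Then we show that a suitable family of cylinders detects the microsupport.

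We end with a comparison with earlier work. The functional dimension of the kernel of a hypoelliptic operator was studied in \cite{Km,Z,Sh}. The integer $d$ is the holonomic defect, whose stability under algebraic operations is proved in \cite{R}. Precise counts of exponentially small singular values for a weighted $\overline\partial$-operator are given in \cite{HSV}. Finiteness for non-holonomic systems under an ellipticity condition is the subject of \cite{SSc}. Our proof borrows the Volterra representation of microdifferential operators from J.-M.~Bony and P.~Schapira \cite{BS}, the reduction to one equation from \cite{K70}, the idea of generic position from \cite{KK}, and the compactness argument of Cartan--Serre in the form of \cite{Sg}. Unlike \cite{Mo10}, we use neither stratifications nor normal forms. On the other hand, our formula allows the domain to shrink, and we do not treat tempered growth on a fixed subanalytic set.

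\section{Notations and review}

\subsection{Microsupport of sheaves}

We follow \cite{KS}. On a complex manifold, complex covectors are identified with their real parts. Let $F$ be a bounded complex of sheaves of $\C$-vector spaces on a real manifold $X$. By definition, $p\notin\MS(F)$ if $(\RG_{\{\varphi\geq0\}}F)_x=0$ for all $C^1$ functions $\varphi$ with $\varphi(x)=0$ and $d\varphi(x)$ near $p$. If $\MS(F)$ lies in the zero section, then $F$ has locally constant cohomology. We also need the following facts.

\begin{enumerate}
\item[(S1)] \cite[5.1.1] Let $X$ be a vector space, $p=(0;\xi)$, and $\gamma$ a closed convex cone with $\xi<0$ on $\gamma\setminus\{0\}$. Let $\phi_\gamma$ be the map from $X$ to $X$ with the $\gamma$-topology, whose open sets are the open sets stable under addition of $\gamma$. Each of the following implies $p\notin\MS(F)$.
\begin{enumerate}
\item[(a)] Near $0$, $F$ is isomorphic to some $F'$ with $R\phi_{\gamma*}F'=0$.
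\item[(b)] For some $\eps>0$ and all $x$ near $0$, $\RG_c((x+\gamma)\cap\{\xi>-\eps\};F)=0$.
\end{enumerate}
\item[(S2)] \cite[2.7.2] Let $(U_u)_{u\in\R}$ be open sets with $U_u=\bigcup_{v<u}U_v$ and all $U_u\setminus U_v$ relatively compact. Suppose that $(\RG_{X\setminus U_u}F)_x=0$ whenever $v\leq u$ and $x\in\big(\bigcap_{w>v}\overline{U_w\setminus U_v}\big)\setminus U_u$. Then the restrictions between the $\RG(U_u;F)$ are isomorphisms.
\item[(S3)] \cite[5.4.19] If $\varphi$ is $C^1$ and proper on $\supp F$, and $d\varphi\notin\MS(F)$ on $\{a\leq\varphi<b\}$, then $\RG(\{\varphi<b\};F)\simeq\RG(\{\varphi\leq a\};F)$.
\item[(S4)] \cite[\S5.3, 5.4.14] If $Z$ is closed and $\MS(F)\cap-\MS(\C_Z)$ lies in the zero section, then $\MS(F_Z)\subset\MS(F)+\MS(\C_Z)$. If $Z=\{g\geq0\}$ has smooth boundary, the fibres of $\MS(\C_Z)$ on the boundary are $\R_{\geq0}\,dg$. If $Z=x+\gamma$, all the fibres lie in $\gamma^\circ=\{\xi;\ \xi\geq0\text{ on }\gamma\}$.
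\end{enumerate}

Now let $X=\C^c\times Y$ and $Y=\C^{e-1}\times\C$, with coordinates $(t,y,s)$ and dual coordinates $(\tau,\eta,\sigma)$. For $a\in\C^c$ put
\begin{equation}\label{eq:pia}
 \pi_a:X\to Y,\qquad \pi_a(t,y,s)=(y,s+\langle a,t\rangle).
\end{equation}
For a complex $G$ on $X$ with compact support, let $\widehat G$ be its transform on $\C^c\times Y$ by the constant sheaf on $\{(x,a,w);\ w=\pi_a(x)\}$. Thus $\widehat G|_{\{a\}\times Y}=R\pi_{a*}G$. The coordinate $\sigma$ is the same on both sides of the conormal bundle of this correspondence. Where $\sigma\neq0$, that bundle is the graph of a contact transformation, the partial Legendre transformation. Hence \cite[Theorem 7.2.1]{KS} gives:
\begin{enumerate}
\item[(S5)] $(0;ds)\in\MS(G)$ if and only if $(0;ds)\in\MS(\widehat G)$.
\end{enumerate}

\subsection{$\D$-modules and microdifferential operators}

Let $X$ be a complex manifold of dimension $n$. For $\M\in D^b_{coh}(\D_X)$, the characteristic variety $\ch\M$ is conic and involutive. We write $\ch_{>k}\M$ for the union of its irreducible components of dimension $>k$.

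A \emph{differential complex} $(E^\bullet,P)$ is a bounded complex of holomorphic vector bundles whose differentials are differential operators. It is the solution complex of $\M=\D_X\otimes_{\Oo_X}(E^\bullet)^*$, and we put $\ch E^\bullet=\ch\M$. Locally every object of $D^b_{coh}(\D_X)$ arises in this way. A \emph{Stein compact set} is a compact set with a basis of Stein neighbourhoods. Near such a set, any matrix of differential operators is the first differential of a complex for which $\M$ is the module presented by the matrix. This is the usual consequence of Cartan's theorems and the syzygy theorem.

For the ring $\E_X$ of microdifferential operators we refer to \cite[Chapter II]{SKK} and \cite{Sc}. It is flat over $\D_X$. The complex of right modules $\RHom_{\D_X}(\M,\D_X)\otimes_{\D_X}\E_X$ has coherent cohomology, and its support is $\ch\M$. A coherent $\E_X$-module is locally free on a dense open set, since this holds for the graded module of a good filtration.

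Take coordinates $z=(z',s)$ with $z'\in\C^{n-1}$, and let $p=(0;ds)$. The ring $\E_p$ is a domain, obtained from the ring $\E_p(0)$ of operators of order $\leq0$ by inverting $\partial_s^{-1}$. The elements of $\E_p(0)$ are the series
\begin{equation}\label{eq:symbol}
 P=\sum_{\alpha,\ j\geq0}a_{\alpha,j}(z)\,\partial_{z'}^\alpha\partial_s^{-|\alpha|-j},\qquad |a_{\alpha,j}|\leq C^{1+|\alpha|+j}j!\,,
\end{equation}
with coefficients holomorphic on a common neighbourhood of $0$.

Let $t=z_1$, and let $\E^\flat\subset\E_p$ be the subring of operators independent of $t$. A \emph{Weierstrass operator} is an operator
\begin{equation}\label{eq:W}
 W=t^m-\sum_{k<m}t^kA_k,
\end{equation}
where $A_k\in\E^\flat\cap\E_p(0)$ and the coefficient $a_{0,0}$ of each $A_k$ vanishes at $0$.

\begin{thm}[\cite{SKK}, II.2.2]\label{thm:division}
For a Weierstrass operator $W$ one has $\E_p=W\E_p\oplus\bigoplus_{k<m}t^k\E^\flat$. If the principal symbol of $P\in\E_p$ is not identically zero on the line $\{(t,0;ds)\}$, then $P=WP'$ with $W$ a Weierstrass operator and $P'$ invertible.
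\end{thm}

Let $X=\C^c\times Y$ be as in \eqref{eq:pia}, and let $q=(0;ds)\in T^*Y$. We call a closed set $\Lambda\subset T^*X$ \emph{$t$-finite at $p$} if $(t,0;ds)\notin\Lambda$ for all small $t\neq0$ in $\C^c$. Let $\varpi:\{\tau=0\}\to T^*Y$ be the projection, and put $\E_{X\to Y}=\E_X/\sum_i\E_X\partial_{t_i}$.

\begin{thm}[\cite{SKK}, II.3.5]\label{thm:direct}
Let $\N$ be a bounded complex of right $\E_X$-modules with coherent cohomology, whose support is $t$-finite at $p$. After restriction to suitable neighbourhoods of $p$ and $q$, the map $\varpi$ is finite on $\supp\N\cap\{\tau=0\}$, and
\[
 \N_Y:=\varpi_*(\N\otimes^L_{\E_X}\E_{X\to Y})
\]
has coherent cohomology over $\E_Y$, with support $\varpi(\supp\N\cap\{\tau=0\})$.
\end{thm}

\subsection{Operator ideals}

Hilbert spaces are separable, $H=\ell^2$, and $\mathcal B(L,L')$ is the space of bounded operators from $L$ to $L'$. An \emph{ideal} $\I$ is a nonzero two-sided ideal of $\mathcal B=\mathcal B(H,H)$. It defines subspaces $\I(L,L')\subset\mathcal B(L,L')$, and it contains the ideal $\I_0$ of finite rank operators. By \cite{Ca}, whether a compact operator $T$ lies in $\I$ depends only on its singular values $s_k(T)$. The property is preserved if they are decreased, or if each is repeated a fixed number of times. For $e\geq1$ put
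\[
 \I_e=\{T;\ s_k(T)=O(\exp(-ck^{1/e}))\text{ for some }c>0\},
\]
and set $d(\I)=\sup\{e\geq0;\ \I_e\subset\I\}$. Then $d(\I_e)=e$.

For a relatively compact open set $V$, let $A(V;E)$ be the Hilbert space of square integrable holomorphic sections of a bundle $E$. We omit $E$ for functions. Between homothetic polydiscs of $\C^e$ with ratio $r<1$, the restriction has the singular values $r^{|\alpha|+e}$, $\alpha\in\mathbb N^e$. So it generates $\I_e$.

\section{Holomorphic solutions modulo an operator ideal}

From now on an ideal $\I$ is fixed.

\subsection{The sheaf $\Q_X$}

Let $\Oo^\I_X(V)$ be the space of continuous linear maps $H\to\Oo_X(V)$ which define an element of $\I(H,A(V'))$ for every $V'\Subset V$. This condition is local, so $\Oo^\I_X$ is a sheaf. Differential operators act on it by composition.

\begin{df}
We put $\Q_X=\Oo^{\mathcal B}_X/\Oo^\I_X$ and $\Sol_\I(\M)=\RHom_{\D_X}(\M,\Q_X)$.
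\end{df}

For a Hilbert space $L$, write $Q(L)=\mathcal B(H,L)/\I(H,L)$.

\begin{lem}\label{lem:coh}
\begin{enumerate}
\item[(i)] For a Stein compact set $K$, the complex $\RG(K;\Q_X\otimes_{\Oo_X}E)$ is $\varinjlim_{V\supset K}Q(A(V;E))$, placed in degree $0$.
\item[(ii)] For $U\subset\C^n$ open and convex, $H^j(U;\Q)=0$ if $j\geq2$. A continuous linear map $\Oo(U)\to\Oo(U')$, with $U'\subset\C^{n'}$ open and convex, induces maps $H^j(U;\Q)\to H^j(U';\Q)$. This construction is additive and functorial. For restrictions and differential operators it gives the usual maps.
\item[(iii)] For $e\geq1$, the sheaf $\Q_{\C^e}$ vanishes if and only if $e\leq d(\I)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider the sheaf of continuous linear maps $T$ from $H$ to $E$-valued $(0,j)$-forms such that $T$ and $\overline\partial T$ are locally in $\I(H,L^2)$. It is a module over the smooth functions, hence soft. On a relatively compact Stein open subset of a Stein manifold, $\overline\partial$ has a bounded linear right inverse on closed $L^2$ forms of positive degree, by H\"ormander's theorem. So these sheaves resolve $\Oo_X^\I\otimes E$, and their sections on $K$ have no higher cohomology. The same holds with $\mathcal B$ in place of $\I$, and (i) follows.

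(ii) Exhaust $U$ by convex open sets $V_k\Subset V_{k+1}$. By (i) for the $\overline{V_k}$ and the Milnor exact sequence, $H^j(U;\Q)=\varprojlim^j Q(A(V_k))$. Since $\Oo(U)$ is dense in each $A(V_k)$, a continuous linear map $\Oo(U)\to\Oo(U')$ defines a morphism of these projective systems, regarded as pro-objects.

(iii) By (i), the stalks vanish exactly when the restriction from a polydisc to some smaller homothetic polydisc lies in $\I$.
\end{proof}

\subsection{Homotopy formulas}

\begin{df}\label{df:finite}
A differential complex $(E^\bullet,P)$ is \emph{$\I$-finite} on a compact set $K$ if the following holds. For each small neighbourhood $V$ of $K$ there are a neighbourhood $V'\subset V$ of $K$ and operators
\[
 h^j\in\mathcal B\big(A(V;E^j),A(V';E^{j-1})\big),\qquad T^j\in\I\big(A(V;E^j),A(V';E^j)\big),
\]
such that every section $f$ of $E^j$ holomorphic near $\overline V$ satisfies
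\begin{equation}\label{eq:homotopy}
 f=Ph^jf+h^{j+1}Pf+T^jf\qquad\text{on }V'.
\end{equation}
\end{df}

\begin{lem}\label{lem:homotopy}
Let $(E^\bullet,P)$ be a differential complex, $\M$ the associated complex of $\D_X$-modules, $F=\Sol_\I(\M)$, and $K$ a Stein compact set.
\begin{enumerate}
\item[(i)] $E^\bullet$ is $\I$-finite on $K$ if and only if $\RG(K;F)=0$.
\item[(ii)] If $\RG(K';F)\to\RG(K;F)$ is an isomorphism for some Stein compact neighbourhood $K'$ of $K$, then $\RG(K;F)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a Hilbert space $L$, consider the complex
\[
 Q(L,K)=\varinjlim_{V\supset K}\mathcal B(L,A(V;E^\bullet))/\I(L,A(V;E^\bullet)).
\]
By Lemma \ref{lem:coh}, $Q(H,K)=\RG(K;F)$. Moreover $Q(L,K)$ is a direct summand of $Q(H,K)$, naturally in $K$. For a bounded complex $L^\bullet$ of Hilbert spaces, define $Q(L^\bullet,K)$ as the total complex.

Say that $E^\bullet$ lies in degrees $0,\dots,m$. Choose neighbourhoods $V\Supset V_0\Supset\dots\Supset V_m$ of $K$. The spaces $L^j=A(V_j;E^j)$ form a complex with bounded differentials. Restriction defines a $0$-cocycle $\iota\in Q(L^\bullet,K)$. If $\iota$ is a coboundary, we obtain \eqref{eq:homotopy}.

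(i) If $\RG(K;F)=0$, then $Q(L^\bullet,K)$ is acyclic, so $\iota$ is a coboundary. Conversely, \eqref{eq:homotopy} shows that any cocycle $g$ of $Q(H,K)$ equals $Phg$.

(ii) Take $V\subset K'$. The map $Q(L^\bullet,K')\to Q(L^\bullet,K)$ is a quasi-isomorphism, so $\iota$ is cohomologous to a cocycle defined near $K'$. Restrict its components to the $V_j$. We get compact operators $\kappa^j$ on $L^j$ which commute with $P$ modulo $\I$, and $\iota\circ(1-\kappa)$ is a coboundary. Each $1-\kappa^j$ is invertible modulo $\I_0\subset\I$, and the inverses again commute with $P$ modulo $\I$. Hence $\iota$ is a coboundary, and (i) applies.
\end{proof}

\section{The microsupport of the solutions modulo an ideal}

We now compute $\MS(\Sol_\I(\M))$. The general statement is in Subsection \ref{sub:general}. Subsection \ref{sub:cyl} eliminates variables on convex cylinders, and Subsection \ref{sub:red} reduces the problem to that case.

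A \emph{convex test} at a nonzero covector $(x;\xi)$ of a vector space is an open convex set $U$ with $C^1$ boundary, such that $x\in\partial U$ and $\xi$ is an exterior conormal to $U$ at $x$.

\subsection{The case of convex cylinders}\label{sub:cyl}

Let $X=\C^n$ and $p=(0;ds)$. For a convex test $U$ at $p$, put
\[
 \Hh^j(U)=H^j(\RG_{X\setminus U}\Q_X)_0 .
\]

\begin{prop}\label{prop:cyl}
\begin{enumerate}
\item[(i)] The action of $\D_{X,0}$ on $\Hh^j(U)$ extends to $\E_{X,p}$.
\item[(ii)] Let $X=\C^c\times Y$ and $U=\C^c\times U'$, and let $\N$ be as in Theorem \ref{thm:direct}. Then
\[
 \N_p\otimes^L_{\E_{X,p}}\Hh^j(U)\simeq(\N_Y)_q\otimes^L_{\E_{Y,q}}\Hh^j(U').
\]
\item[(iii)] If $n=1$, every nonzero element of $\E_{X,p}$ acts bijectively on $\Hh^j(U)$.
\end{enumerate}
\end{prop}

The proof needs three lemmas. The first transfers identities between operators on holomorphic functions to the groups $\Hh^j(U)$.

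Let $B$ run through the convex open neighbourhoods of $0$, and put
\[
 \Cc(U)=\varinjlim_B\Oo(U\cap B)/\Oo(B).
\]
We call a linear map $\Cc(U)\to\Cc(U')$ \emph{continuous} if, for every $B$, it is induced by a continuous linear map $\Oo(U\cap B)\to\Oo(U'\cap B')$ for some $B'$.

Let $r^j_B:H^j(B;\Q)\to H^j(U\cap B;\Q)$ be the restriction. As $\varinjlim_BH^1(B;\Q)=0$, we have
\begin{equation}\label{eq:Hj}
 \Hh^0(U)=\varinjlim\ker r^0_B,\qquad \Hh^{j+1}(U)=\varinjlim\operatorname{coker}r^j_B\quad(j=0,1),
\end{equation}
and the other groups vanish.

\begin{lem}\label{lem:functor}
$\Hh^j(U)$ is an additive functor of $\Cc(U)$ with respect to continuous maps.
\end{lem}

\begin{proof}
Let $v:L\to\Oo(U'\cap B')$ be continuous, with $L$ a Fr\'echet space, and suppose that every $vf$ has class $0$ in $\Cc(U')$. Let $(B_k')$ be a basis of convex neighbourhoods of $0$ in $B'$. The pairs $(f,g)\in L\times\Oo(B_k')$ with $vf=g$ on $U'\cap B_k'$ form a Fr\'echet space which injects into $L$. These spaces cover $L$. By the theorems of Baire and Banach, one of them maps isomorphically onto $L$. So, after restriction, $v$ factors continuously through some $\Oo(B_k')$.

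Hence, after shrinking $B'$, a representative of a continuous map sends $\Oo(B)$ continuously to $\Oo(B')$. By Lemma \ref{lem:coh}(ii), it acts on the kernels and cokernels in \eqref{eq:Hj}. Likewise, two representatives differ by a continuous map $\Oo(U\cap B)\to\Oo(B')$. Such a map induces zero on these kernels and cokernels.
\end{proof}

Next we recall the action of $\E_p(0)$ defined in \cite{BS}. We include the estimates, because the division lemma depends on them. Consider the convex \emph{boxes}
\[
 B=\left\{|s+\eps|<2\eps,\quad
 \begin{aligned}
 |z_1|&<\delta+2K\eps-K|s+\eps|,\\
 |z_i|&<3K\eps-K|s+\eps|\quad(2\leq i\leq n-1)
 \end{aligned}\right\},
\]
where $K\geq1$ and $\delta\geq K\eps$. In general we take $\delta=K\eps$, with $K$ large and then $\eps$ small. If $U$ is invariant under translations in $t=z_1$, we also use boxes in which $\delta$ is chosen first, then $K$, then $\eps$. We then call $t$ \emph{distinguished}. In both cases $\overline B\cap\{s=-\eps\}\subset U$ for small $\eps$, because $\partial U$ is tangent to $\{\re s=0\}$. The boxes of either kind form a basis of neighbourhoods of $0$.

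For $P$ as in \eqref{eq:symbol}, let $P_B$ be the series in which $\partial_s^{-1}$ is replaced by $\int_{-\eps}^s$.

Let $\Omega$ be $B$ or $U\cap B$. Take a closed polydisc in a slice $\Omega\cap\{s=s^0\}$, with centre $w\in\C^{n-1}$ and radii $r_i=r>0$. For a distinguished variable take instead $w_1=0$ and $r_1\geq\delta$. Let $s(u)$ be the point of the segment $[s^0,-\eps]$ at distance $u$ from $s^0$. By the shape of $B$ and the convexity of $U$, the polydisc with radii $r_i+Ku$ lies in the slice $\Omega\cap\{s=s(u)\}$. For $f=\sum f_\alpha(s)(z'-w)^\alpha$ in $\Oo(\Omega)$, put
\begin{equation}\label{eq:norm}
 \|f\|=\sum_\alpha\sup_u\Big(|f_\alpha(s(u))|\,(r+Ku)\prod_i(r_i+Ku)^{\alpha_i}\Big).
\end{equation}
A compact subset of $\Omega$ is covered by such polydiscs with a common $r$, chosen so that the corresponding seminorms are uniformly dominated by the supremum on a larger compact set. So a series of operators converges on the Fr\'echet space $\Oo(\Omega)$ if it has summable bounds valid for all the seminorms \eqref{eq:norm}.

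\begin{lem}\label{lem:volterra}
Let $P,P'\in\E_p(0)$, and let $\delta$, $1/K$, $\eps$ be small enough, in the order described above.
\begin{enumerate}
\item[(i)] $P_B$ is a continuous operator on $\Oo(\Omega)$, and $(PP')_B=P_BP'_B$.
\item[(ii)] If $P$ is independent of $t$ and $a_{0,0}(0)=0$, then $\|P_Bf\|\leq C'(K\eps+1/K)\|f\|$, where $C'$ depends only on $P$.
\item[(iii)] Fix such a box $B_1$. For all boxes $B$ of the same kind with small enough parameters, $P_{B_1}-P_B$ maps $\Oo(U\cap B_1)$ continuously into $\Oo(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
The weights in \eqref{eq:norm} increase with $u$, and $u\leq\ell:=|s^0+\eps|<2\eps$. Hence $\partial_s^{-j}$ has norm at most $(2\eps)^j/j!$. For $k\geq1$ we have
\[
 \int_u^\ell\frac{k\,dv}{(r+Kv)^{k+1}}\leq\frac{1}{K(r+Ku)^k},\qquad
 \int_u^\ell\frac{k\,dv}{(r_1+Kv)^{k}}\leq\frac{2}{K(r_1+Ku)^{k-1}}.
\]
The second inequality concerns a distinguished variable, and for $k=1$ it uses $r_1\geq K\eps$. So each $\partial_{z_i}\partial_s^{-1}$ has norm at most $2/K$. By Cauchy's inequalities, multiplication by $a_{\alpha,j}$ has norm at most $2C^{1+|\alpha|+j}j!$ on a small box. The term of index $(\alpha,j)$ therefore has norm at most
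\[
 2C(2C/K)^{|\alpha|}(2C\eps)^j .
\]
This proves convergence. Under the hypothesis of (ii), multiplication by $a_{0,0}$ has norm $O(K\eps)$, which gives (ii).

The integral $\int_{-\eps}^s$ raises the order of vanishing along $s=-\eps$ and satisfies the Leibniz rule for $\partial_s^{-1}$. So $(PP')_Bf$ and $P_BP'_Bf$ have the same Taylor expansion in $s+\eps$, each coefficient being given by a finite sum. As $\Omega$ is connected, they are equal.

For (iii), let $\delta_1,K_1,\eps_1$ be the parameters of $B_1$. The difference, applied to $f$, is
\[
 \sum_{(\alpha,j)\neq0}a_{\alpha,j}(z)\int_{-\eps_1}^{-\eps}\frac{(s-v)^{|\alpha|+j-1}}{(|\alpha|+j-1)!}\,\partial_{z'}^\alpha f(z',v)\,dv .
\]
The slice $U\cap\{s=v\}$ contains a polydisc centred at $0$ of radius $R(v)\geq3K_1|v|$, and $R(v)/|v|\to\infty$ as $v\to0$. Take $3\delta<\delta_1$, and $\eps$ small with respect to $K$. Then, for $z\in B$ and $v\in[-\eps_1,-\eps]$, the polydisc of centre $z'$ and radius $K_1|v|$ in the slice $s=v$ stays in a compact subset of $U\cap B_1$. Also $|s-v|\leq2|v|$. By Cauchy's inequalities, the term of index $(\alpha,j)$ is bounded on $B$ by a constant times
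\[
 (|\alpha|+j)(2C/K_1)^{|\alpha|}(2C\eps_1)^j\sup|f|,
\]
the supremum being taken on that compact set. The series converges on $B$.
\end{proof}

Thus $\E_p(0)$ acts on $\Cc(U)$ by continuous maps. The map $\partial_s$ is inverse to $\partial_s^{-1}$ on $\Cc(U)$, since $f(z',-\eps)$ is holomorphic near $0$. So $\E_p$ acts by continuous maps, extending the action of $\D_{X,0}$. By Lemma \ref{lem:functor}, it acts on $\Hh^j(U)$.

Suppose now that $X=\C\times X_1$ and $U=\C\times U_1$. The inclusion of the functions independent of $t$ gives a map $\iota:\Hh^j(U_1)\to\Hh^j(U)$. It is linear over the microdifferential operators of $X_1$, and $\partial_t\iota=0$.

\begin{lem}\label{lem:div}
For a Weierstrass operator $W$ of degree $m$, the map
\[
 \Hh^j(U)\oplus\Hh^j(U_1)^m\to\Hh^j(U),\qquad(g,(g_k))\mapsto Wg+\sum_{k<m}t^k\iota g_k,
\]
is bijective.
\end{lem}

\begin{proof}
Use boxes in which $t$ is distinguished. Put $Sf=(f-f|_{t=0})/t$. The map $(g,(g_k))\mapsto t^mg+\sum t^kg_k$ identifies $\Oo(\Omega)\oplus\Oo(\Omega\cap\{t=0\})^m$ with $\Oo(\Omega)$. With this identification, the map $(g,(g_k))\mapsto W_Bg+\sum t^kg_k$ becomes
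\[
 1-\sum_{k<m}t^k(A_k)_BS^m .
\]
For the seminorms \eqref{eq:norm}, $t$ has norm at most $3\delta$ and $S$ has norm at most $1/\delta$. Given $\delta$, Lemma \ref{lem:volterra}(ii) lets us choose $K$ and then $\eps$ so that the sum has norm at most $1/2$. The Neumann series shows that our map is a topological isomorphism, both for $\Omega=B$ and for $\Omega=U\cap B$.

It therefore induces isomorphisms on the kernels and cokernels of the $r_B^j$. By Lemma \ref{lem:volterra}(iii), these isomorphisms commute with the transition maps along a suitable sequence of boxes shrinking to $0$. We conclude by \eqref{eq:Hj}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cyl}]
Part (i) was proved above.

(ii) By Theorem \ref{thm:direct}, the direct image of $\N$ along $t_1$ has coherent cohomology, and its support is finite with respect to $(t_2,\dots,t_c)$. By induction we may assume $c=1$. Let $\Gamma\in D^-(\E_{X,p})$ be the cone of the morphism
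\[
 \E_{X\to Y,p}\otimes^L_{\E_{Y,q}}\Hh^j(U')\to\Hh^j(U)
\]
defined by $\iota$. We must prove that $\N_p\otimes^L\Gamma=0$, and we may assume that $\N$ is a module.

By Theorem \ref{thm:division}, $W$ is injective on $\E_{X\to Y,p}$, with cokernel $\bigoplus_{k<m}t^k\E_{Y,q}$. So Lemma \ref{lem:div} says that $(\E_p/W\E_p)\otimes^L\Gamma=0$. In general, $t$-finiteness and Theorem \ref{thm:division} show that every element of $\N_p$ is killed by a Weierstrass operator. Hence there is an exact sequence
\[
 0\to\N'_p\to\bigoplus_i\E_p/W_i\E_p\to\N_p\to0,
\]
where $\N'$ is again coherent with $t$-finite support. It gives $H^k(\N_p\otimes^L\Gamma)\simeq H^{k+1}(\N'_p\otimes^L\Gamma)$. Since $\Gamma$ is bounded above, descending induction on $k$ proves the vanishing for all such modules.

(iii) Up to an invertible factor, the operator is $W=s^m-R$ with $R$ of order $\leq-1$. Here $B$ is a disc centred at $-\eps$, and $R_B$ is a Volterra operator with bounded holomorphic kernel. As $s$ does not vanish on $U$, the operator $W_B=s^m(1-s^{-m}R_B)$ is invertible on $\Oo(U\cap B)$. Exhaust $B$ by concentric discs $V_k\ni0$. On $A(V_k)$, multiplication by $s^m$ is Fredholm and $R_B$ is compact. So $W_B$ is bijective on each $Q(A(V_k))$, hence on $H^j(B;\Q)$. We pass to the limit as in Lemma \ref{lem:div}.
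\end{proof}

\subsection{Reduction to cylinders}\label{sub:red}

The next statement holds for an arbitrary complex of sheaves. We keep the notation \eqref{eq:pia}, with $p=(0;ds)$.

\begin{prop}\label{prop:red}
Let $F$ be a bounded complex of sheaves near $0\in X=\C^c\times Y$. Suppose that:
\begin{enumerate}
\item[(i)] $\MS(F)$ is $t$-finite at $p$;
\item[(ii)] $(\RG_{X\setminus U}F)_x=0$ for all $(x;\xi)$ near $p$ and all convex tests at $(x;\xi)$ of the form $U=\pi_a^{-1}(U')$.
\end{enumerate}
Then $p\notin\MS(F)$.
\end{prop}

We first treat $c=0$.

\begin{lem}\label{lem:convex}
Let $F$ be a bounded complex of sheaves on an open subset $X$ of a real vector space, and let $\Omega$ be an open set of nonzero covectors. If $(\RG_{X\setminus U}F)_x=0$ for all convex tests $U$ at all $(x;\xi)\in\Omega$, then $\MS(F)\cap\Omega=\emptyset$.
\end{lem}

\begin{proof}
Take coordinates $(x_1,x')$ in which the given point of $\Omega$ is $(0;dx_1)$. Extending $F$ by zero, we may assume that $X$ is the whole space. Choose $\rho>0$ and a neighbourhood $V$ of $0$ with $(x;dx_1+\xi')\in\Omega$ for $x\in V$ and $|\xi'|\leq\rho$. Put
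\[
 \gamma=\{x_1+\rho|x'|\leq0\},\qquad\gamma_b=b+\operatorname{Int}\gamma,\qquad X_0=\{x_1<-\eps\}.
\]
Fix $\eps>0$ and $b^0$ such that $0\in\gamma_{b^0}$ and $\overline{\gamma_{b^0}}\setminus X_0\subset V$.

Let $\gamma_b\subset\gamma_{b^0}$. The sets $\gamma_b\cap X_0$ and $\gamma_b$ are $\{x_1+\psi_i(|x'-b'|)<0\}$ for $i=0,1$, where $\psi_1(r)=\rho|r|-b_1$ and $\psi_0=\max(\psi_1,\eps)$. Convolve the $\psi_i$ with an even mollifier of width $1/k$. We get smooth even convex functions $\psi_{0,k}\geq\psi_{1,k}$, with slopes at most $\rho$ in absolute value. They agree outside a compact set and decrease to the $\psi_i$ as $k\to\infty$. The convex sets
\[
 U_{u,k}=\{x_1+((1-u)\psi_{0,k}+u\psi_{1,k})(|x'-b'|)<0\},\qquad0\leq u\leq1,
\]
increase with $u$. For large $k$ they agree outside a compact subset of $V$. By (S2), $\RG(U_{1,k};F)\simeq\RG(U_{0,k};F)$. Letting $k\to\infty$, we get $\RG(\gamma_b;\RG_{X\setminus X_0}F)=0$.

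The $\gamma_b$ form a basis of the $\gamma$-topology of $\gamma_{b^0}$. So $F'=\RG_{\gamma_{b^0}\setminus X_0}F$ satisfies (S1)(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
We begin by cutting off $F$. By (i), there is $\delta>0$ with $(t,0;ds)\notin\MS(F)$ for $0<|t|\leq\delta$. By compactness, there is $\rho>0$ with
\begin{equation}\label{eq:free}
 (t,0;ds+\langle a,dt\rangle)\notin\MS(F)\qquad\text{for }|t|=\delta,\ |a|\leq\rho .
\end{equation}
Put $C=2\delta/\rho$ and $g=\delta^2-|t|^2-C\re s$. Let $L$ be a small compact neighbourhood of $0$ in $Y$, and put $G=F_Z$ with $Z=\{g\geq0\}\cap(\C^c\times L)$. Then $G$ has compact support and equals $F$ near $0$.

At a point $(t,0)$ with $|t|=\delta$ we have $-dg=C\,ds+2\langle\bar t,dt\rangle$. This covector, and every $ds-\lambda\,dg$ with $\lambda\geq0$, is a positive multiple of a covector in \eqref{eq:free}. So (S4) gives $(t,0;ds)\notin\MS(G)$. Consequently
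\[
 \MS(G)\cap\{(t,0;ds);\ t\in\C^c\}\subset\{p\}.
\]

Let $a$ be small and let $(w;\zeta)$ be near $q=(0;ds)\in T^*Y$. By compactness, any covector $(x;\pi_a^*\zeta)\in\MS(G)$ with $\pi_a(x)=w$ is near $p$. Let $U'$ be a convex test at $(w;\zeta)$. By (ii), $\RG_{X\setminus\pi_a^{-1}U'}G$ vanishes on the whole fibre $\pi_a^{-1}(w)$. By proper base change, $G_a=R\pi_{a*}G$ satisfies $(\RG_{Y\setminus U'}G_a)_w=0$. Lemma \ref{lem:convex} shows that $\MS(G_a)$ misses a neighbourhood of $q$ which does not depend on $a$.

We can therefore choose a neighbourhood $Y_1$ of $0$ and a closed convex cone $\gamma\subset Y$, with $\re s<0$ on $\gamma\setminus\{0\}$, such that $\MS(G_a)$ contains no nonzero covector of $Y_1\times(-\gamma^\circ)$ for any small $a$. By (S4), $ds$ is not in the microsupport of $(G_a)_{w+\gamma}$ at any point of $Y_1$. For small $\eps$ and all $w$ near $0$, the set $(w+\gamma)\cap\{\re s\geq-\eps\}$ lies in $Y_1$. So (S3) gives
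\[
 \RG_c\big((w+\gamma)\cap\{\re s>-\eps\};G_a\big)=0 .
\]
This is condition (S1)(b) for $\widehat G$ and the cone $\{0\}\times\gamma$. Hence $(0;ds)\notin\MS(\widehat G)$, and (S5) gives $p\notin\MS(G)$.
\end{proof}

The dimension of the characteristic variety enters through the following lemma.

\begin{lem}\label{lem:generic}
Let $\Lambda$ be a conic analytic set of dimension at most $n+e$ near a nonzero covector $p$, with $1\leq e\leq n$. There are local coordinates $(t,y,s)\in\C^{n-e}\times\C^{e-1}\times\C$ in which $p=(0;ds)$ and $\Lambda$ is $t$-finite at $p$.
\end{lem}

\begin{proof}
Put $c=n-e$, and start from coordinates $(z',s)$ with $p=(0;ds)$. Let $\Pi$ be the manifold of pairs $(l,f)$, where $l:\C^c\to\C^{n-1}$ is linear and injective, and $f(z')$ is a polynomial with terms of degrees $2$ and $3$. The map
\[
 \Psi:\C^c\times\Pi\to\{\sigma=1\},\qquad\Psi(t,l,f)=\big(lt,f(lt);\,ds-df(lt)\big),
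\]
sends $\{0\}\times\Pi$ to $p$. It is a submersion where $t\neq0$, because the value and the differential of $f$ at a nonzero point can be prescribed.

The set $\Lambda$ has codimension at least $c$ in $\{\sigma=1\}$. Near a point of $\{0\}\times\Pi$, let $\Lambda'$ be the union of the components of $\Psi^{-1}(\Lambda)$ which are not contained in $\{t=0\}$. Then $\dim\Lambda'\leq\dim\Pi$, so $\dim(\Lambda'\cap\{t=0\})<\dim\Pi$. Choose $(l,f)$ with $(0,l,f)\notin\Lambda'$. Replace $s$ by $s-f(z')$, and change $z'$ linearly so that $l$ is the inclusion of the first $c$ coordinates.
\end{proof}

\subsection{The general statement}\label{sub:general}

\begin{thm}\label{thm:main}
Let $X$ be a complex manifold of dimension $n$, let $\M\in D^b_{coh}(\D_X)$, and let $\I$ be an ideal with $d(\I)=d$. Then
\[
 \MS(\Sol_\I(\M))=\ch_{>n+d}\M .
\]
In particular, $\Sol_\I(\M)=0$ if and only if $\dim\ch\M\leq n+d$.
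\end{thm}

\begin{proof}
If $d\geq n$, both sides are empty by Lemma \ref{lem:coh}. So let $d<n$. Put
\[
 F=\Sol_\I(\M),\qquad\Lambda=\ch\M,\qquad\N=\RHom_{\D_X}(\M,\D_X)\otimes_{\D_X}\E_X .
\]
The question is local, so we may assume that $\M$ comes from a differential complex. Let $U$ be a convex test at $p=(x;\xi)$ in a holomorphic chart. An affine change of coordinates brings $p$ to $(0;ds)$. By Proposition \ref{prop:cyl}(i), the truncations of $(\RG_{X\setminus U}\Q_X)_x$ give a finite filtration of $(\RG_{X\setminus U}F)_x$ with graded pieces
\begin{equation}\label{eq:pieces}
 \N_p\otimes^L_{\E_{X,p}}\Hh^j(U)[-j].
\end{equation}
These vanish if $p\notin\Lambda$. By Lemma \ref{lem:convex}, $\MS(F)\subset\Lambda$ outside the zero section.

\emph{Step 1: the inclusion $\subset$ outside the zero section.} Let $p\in\Lambda$ be a nonzero covector near which $\dim\Lambda\leq n+d$. Put $e=\max(d,1)$, and take the coordinates of Lemma \ref{lem:generic}. Condition (i) of Proposition \ref{prop:red} holds. We check (ii).

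The sets $\{(x;\pi_a^*\zeta);\ \pi_a(x)=w\}$ are the fibres of the holomorphic map
\[
 (t,y,s;\tau,\eta,\sigma)\mapsto\big(\tau/\sigma,\ y,\ s+\langle\tau/\sigma,t\rangle,\ \eta,\ \sigma\big).
\]
The restriction of this map to $\Lambda$ has a fibre of dimension $0$ at $p$, hence at all nearby points. Let $U=\pi_a^{-1}(U')$ be a convex test at such a point $p_1\in\Lambda$. In the affine coordinates $(t,\pi_a)$, normalized at $p_1$, the set $U$ is a cylinder and $\Lambda$ is $t$-finite. By Proposition \ref{prop:cyl}(ii), the pieces \eqref{eq:pieces} at $p_1$ are the $(\N_Y)_q\otimes^L\Hh^j(U')[-j]$, where $\dim Y=e$.

If $d\geq1$, they vanish because $\Q_Y=0$. If $d=0$, then $Y=\C$ and $\Lambda$ is Lagrangian near $p$. The canonical form vanishes on $\Lambda$, so $s$ is locally constant on $\Lambda\cap\{\tau=0\}$. Hence the cohomology modules of $(\N_Y)_q$ are finitely generated torsion modules. They have left resolutions by finite sums of modules $\E_q/W\E_q$ with $W\neq0$, and the pieces vanish by Proposition \ref{prop:cyl}(iii).

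In both cases Proposition \ref{prop:red} gives $p\notin\MS(F)$.

\emph{Step 2: the zero section.} Suppose that $(x;0)\notin\ch_{>n+d}\M$. This closed conic set then has no point over a neighbourhood of $x$. By Step 1, $F$ has locally constant cohomology there. Lemma \ref{lem:homotopy}(ii), applied to a point and a small closed ball around it, shows that $F=0$ near $x$.

\emph{Step 3: the inclusion $\supset$.} First let $Y=\C^e$ with $e>d$. We claim that $\MS(\Q_Y)=T^*Y$. This set is invariant under the complex affine group, which is transitive on nonzero covectors. If the claim were false, $\Q_Y$ would be locally constant. It would then vanish by Lemma \ref{lem:homotopy}(ii), contrary to Lemma \ref{lem:coh}(iii).

Now let $p\in\Lambda$ be a nonzero covector near which $\Lambda$ has pure dimension $n+e$, with $e>d$. Such points are dense in $\ch_{>n+d}\M$, so it suffices to prove that $p\in\MS(F)$. Take the coordinates of Lemma \ref{lem:generic}. The set $\Lambda\cap\{\tau=0\}$ has dimension at least $2e$ at $p$, and $\varpi$ is finite on it. By Theorem \ref{thm:direct}, the support of $\N_Y$ is a neighbourhood of $q$.

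By the claim and Lemma \ref{lem:convex}, there are points $q_1$ arbitrarily close to $q$ with two properties. The cohomology modules of $(\N_Y)_{q_1}$ are free. Moreover, some convex test $U'$ at $q_1$ has $\Hh^j(U')\neq0$ for some $j$. Put $U=\C^{n-e}\times U'$, and let $\Sigma$ be the direct sum of the $(\RG_{X\setminus U}F)_x$ over the finitely many points $(x;\xi)\in\Lambda\cap\varpi^{-1}(q_1)$. By \eqref{eq:pieces} and Proposition \ref{prop:cyl}(ii), $\Sigma$ has a filtration with graded pieces $(\N_Y)_{q_1}\otimes^L\Hh^j(U')[-j]$. Take $i$ and $j$ maximal with $H^i(\N_Y)_{q_1}\neq0$ and $\Hh^j(U')\neq0$. Then
\[
 H^{i+j}(\Sigma)\simeq H^i(\N_Y)_{q_1}\otimes_{\E_{Y,q_1}}\Hh^j(U')\neq0 .
\]
So one of the points $(x;\xi)$ lies in $\MS(F)$. These points tend to $p$ as $q_1\to q$, and $\MS(F)$ is closed.
\end{proof}

We can now prove the finiteness theorem.

\begin{thm}\label{thm:finite}
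Let $E^\bullet$ be a differential complex on a complex manifold $X$ of dimension $n$, and let $d\geq0$.
\begin{enumerate}
\item[(i)] If $\dim\ch E^\bullet\leq n+d$, then $E^\bullet$ is $\I_d$-finite on every Stein compact set, and in particular at every point.
\item[(ii)] If $E^\bullet$ is $\I$-finite at every point, for an ideal $\I$ which does not contain $\I_{d+1}$, then $\dim\ch E^\bullet\leq n+d$.
\item[(iii)] Let $X$ be a complexification of a compact real analytic manifold $N$. If $\ch E^\bullet$ has dimension at most $n+d$ at each nonzero covector of $T^*_NX$, then $E^\bullet$ is $\I_d$-finite on $N$.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (i) and (ii) follow from Theorem \ref{thm:main} and Lemma \ref{lem:homotopy}(i).

For (iii), let $F=\Sol_{\I_d}(\M)$, where $\M$ is associated with $E^\bullet$. By Theorem \ref{thm:main}, $\MS(F)\cap T^*_NX$ lies in the zero section. Let $\psi$ be the squared distance to $N$ for a Hermitian metric. It is strictly plurisubharmonic near $N$, so $N$ and $N_\eps=\{\psi\leq\eps\}$ are Stein compact sets for small $\eps$. The direction of $d\psi$ approaches $T^*_NX$ as $\psi\to0$. Hence $d\psi\notin\MS(F)$ on a punctured neighbourhood of $N$. By (S3) and passage to the limit, $\RG(N_\eps;F)\simeq\RG(N;F)$. Lemma \ref{lem:homotopy} concludes.
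\end{proof}

Finally, give $N$ an analytic Riemannian metric. A function has \emph{frequency at most $\lambda$} if it is a sum of eigenfunctions of the Laplacian with eigenvalues at most $\lambda^2$.

\begin{cor}\label{cor:quasi}
Let $P$ be a matrix of analytic differential operators on $N$. Suppose that the characteristic variety of the system $Pu=0$ has complex dimension at most $n+d$ at each nonzero real covector. For every $\delta>0$ there is a constant $C$ with the following property. If $\lambda\geq1$ and $L$ is a vector space of vector-valued functions of frequency at most $\lambda$ satisfying
\[
 \|Pu\|_{L^2}\leq e^{-\delta\lambda}\|u\|_{L^2}\qquad(u\in L),
\]
then $\dim L\leq C\lambda^d$.
\end{cor}

\begin{proof}
Put $\|u\|_\eps=\|e^{\eps\sqrt\Delta}u\|_{L^2}$. By \cite{Se} and the closed graph theorem, the Hilbert spaces defined by these norms for $\eps>0$ and the spaces $A(V)$ for $V\supset N$ form equivalent inductive systems. Choose $0<\eps\leq\delta/2$ with $\|Pu\|_{2\eps}\leq C_1\|u\|_{\delta/2}$. For $u\in L$,
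\[
 \|Pu\|_\eps\leq\|Pu\|_0^{1/2}\|Pu\|_{2\eps}^{1/2}\leq C_1^{1/2}e^{-\delta\lambda/4}\|u\|_0 .
\]
Choose $V$ so small that functions with finite norm $\|\cdot\|_\eps$ extend holomorphically near $\overline V$, with a bound in $A(V)$. Complete $P$ to a differential complex with the same characteristic variety. Theorem \ref{thm:finite}(iii) gives $u=hPu+Tu$ with $T\in\I_d$. For large $\lambda$ and $u\in L$ we deduce
\[
 \|Tu\|_{A(V')}\geq c_1\|u\|_0\geq c_2e^{-\delta\lambda/2}\|u\|_{A(V)} .
\]
So $s_{\dim L}(T)\geq c_2e^{-\delta\lambda/2}$, which gives the bound. For bounded $\lambda$ there is nothing to prove.
\end{proof}

The system $\partial_1u=\dots=\partial_{n-d}u=0$ on a flat torus shows that the exponent $d$ cannot be lowered.

\end{document}
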